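\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\tM}{\widetilde M}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Lyapunov decay and saturation of the Loschmidt echo]{Lyapunov decay and saturation of the quantum Loschmidt echo on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

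\begin{abstract}
We let a wave packet evolve under the semiclassical Schr\"odinger equation on a compact negatively curved surface, perturbed by a small multiple of a fixed smooth Gaussian potential. We determine the mean fidelity between two independently perturbed evolutions, up to a factor $\hbar^{o(1)}$, until any multiple of the Ehrenfest time. It decays exponentially at a rate independent of the perturbation, as predicted by Jalabert and Pastawski, and then saturates at the inverse of the number of energy levels under the packet. The rate equals the Lyapunov exponent if and only if the curvature is constant. On a shorter logarithmic range of times, we obtain the same rate for the fidelity of a coherent state with its unperturbed evolution. We also show that the entropy of the mean state grows at the Lyapunov rate on every such surface.
\end{abstract}

\keywords{Loschmidt echo, Quantum chaos, Semiclassical analysis, Geodesic flows, Topological pressure}
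\subjclass[2020]{81Q50, 58J51, 37D40, 35Q41}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected and oriented surface without boundary, of negative and possibly variable curvature. This article concerns the sensitivity to the potential $V$ of the solution of
\begin{equation}\label{e:schr}
i\hbar\,\partial_tu_V=(P_0+\eps V)u_V,\qquad u_V(0)=\psi_\hbar,\qquad P_0:=-\tfrac{\hbar^2}{2}\Delta_g .
\end{equation}
The geodesic flow $G^t$ on $S^*M$ separates nearby points exponentially fast, whereas \eqref{e:schr} preserves the distance between two states. Peres~\cite{Pe} proposed to look for the quantum trace of this instability by fixing the state and varying the Hamiltonian. The squared overlap of the two resulting solutions is called the \emph{fidelity}, or \emph{quantum Loschmidt echo}.

\subsection{The predictions}

Jalabert and Pastawski~\cite{JP} considered a narrow Gaussian wave packet and averaged the echo over a static random potential. They predicted that, when the perturbation is classically weak but strong enough at the quantum level, the mean echo decays exponentially, at a rate which \emph{does not depend on the perturbation} and is the Lyapunov exponent of the classical flow. This is the \emph{Lyapunov regime}; see also~\cite{JSB} and the review~\cite{GPSZ}. The decay should stop at a \emph{saturation value}, the inverse of the dimension of the accessible Hilbert space~\cite{Pe,GG}. Silvestrov, Tworzyd{\l}o and Beenakker~\cite{STB} argued that, for a nonuniform expansion rate, the Lyapunov exponent has to be replaced by the decay rate of the mean inverse Jacobian. A related prediction of Zurek and Paz~\cite{ZP} is that a noisy chaotic quantum system produces entropy at the Lyapunov rate. Its link with the echo is discussed in~\cite{CDPZ}.

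The derivation in~\cite{JP} expands the propagator as a sum over classical paths and discards the interference terms. The difficulty in justifying it is that the number of paths is a negative power of $\hbar$, while the quantity to be computed is a positive power of $\hbar$. Moreover, the decay can last beyond the Ehrenfest time, where Egorov's theorem is not available.

\subsection{Earlier mathematical results}

These predictions motivated the work of Eswarathasan and Rivi\`ere~\cite{ER}, which is our starting point. On hyperbolic surfaces and for $\eps\gg\sqrt\hbar$, they proved that arbitrary initial data equidistribute under most perturbations, at times of order $|\log\eps|$ below the Ehrenfest time. They did not estimate the echo. Rivi\`ere~\cite{Ri} continued this study and derived some properties of the echo for data in a small spectral window. The echo of wave packets was studied in~\cite{BS,CR} by Gaussian approximation, and its semiclassical limit was described on Zoll manifolds~\cite{MR} and flat tori~\cite{RU}. None of these works gives the Lyapunov rate or the saturation value. To our knowledge, neither had been established for a chaotic Hamiltonian flow.

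The closest works in method are those of Ingremeau and Vogel~\cite{IV1,IV2}, who use a random perturbation oscillating on a scale $\hbar^\beta$ to decorrelate the phases of different trajectories, and of Moy~\cite{Mo1,Mo2}, who studies long time trace formulas and spectral statistics for such perturbations. We use the same idea of decorrelation, but our potential does not depend on $\hbar$.

\section{Statement of the main results}

Let $(e_n)_{n\ge1}$ be a real orthonormal basis of Laplace eigenfunctions, ordered by eigenvalue, and let $(g_n)$ be independent standard Gaussian variables. We set
\begin{equation}\label{e:V}
V:=\sum_{n\geq1}c_ng_ne_n,\qquad C_k^{-1}\exp(-n^{1/k})\le c_n\le C_kn^{-k}\quad\text{for all }k,n\ge1 .
\end{equation}
One may take $c_n=\exp(-\log^2n)$. The potential $V$ is almost surely smooth. We fix two exponents and put
\begin{equation}\label{e:param}
\eps=\hbar^a,\qquad w=\hbar^b,\qquad 0<b\le\tfrac12,\qquad b<a<1 .
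\end{equation}
Given $\rho_0=(y_0,\eta_0)\in S^*M$, the initial state is the normalized wave packet which reads, in normal coordinates centered at $y_0$,
$$\psi_\hbar(y)=C_\hbar\,\chi_0(y)\exp\Big(\frac i\hbar\,\eta_0\cdot y-\frac{w^2|y|^2}{2\hbar^2}\Big).$$
Here $\chi_0$ is a cutoff with small support, equal to $1$ near $0$. The momentum spread of $\psi_\hbar$ is $w$, and $b=1/2$ gives the usual coherent states. With $V'$ an independent copy of $V$, we consider the two echoes and the mean state
$$F(t):=|\la u_V(t),u_{V'}(t)\ra|^2,\qquad F_0(t):=|\la u_V(t),u_0(t)\ra|^2,\qquad \varrho(t):=\IE\,|u_V(t)\ra\la u_V(t)| .$$
Note that $\IE F=\Tr\varrho^2$ and $\IE F_0=\la\varrho u_0,u_0\ra$.

We now introduce the classical quantities. Let $U^u>0$ be the unstable Riccati solution on $S^*M$, let $U_+$ be its maximum, and let $J^u_t:=\exp\int_0^tU^u\circ G^\tau d\tau$ be the unstable Jacobian. The Lyapunov exponent $\lambda$ is the Liouville average of $U^u$. Let $\sP(q)$ be the topological pressure of $-qU^u$, and set
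$$\Lambda:=-\sP(2)>0 .$$
One has $\Lambda\le\lambda$, \emph{with equality if and only if the curvature is constant} (paragraph~\ref{ss:pressure}). Finally, let
$$L:=|\log\hbar|,\qquad \ell:=\hbar/\eps,$$
and define $t_1$ by $wJ^u_{t_1}(\rho_0)=1$. The length $\ell$ is the distance over which the perturbation destroys coherence, and $t_1$ is the time at which the packet reaches macroscopic size. Put
\begin{equation}\label{e:D}
D(t):=\min\Big(1,\frac\ell w\Big)\times
\begin{cases}
\min\Big(1,\dfrac{\ell}{wJ^u_t(\rho_0)}\Big)&\text{if }t\le t_1,\\[2mm]
\ell\,e^{-\Lambda(t-t_1)}&\text{if }t\ge t_1 .
\end{cases}
\end{equation}
In all the statements, \eqref{e:V} and \eqref{e:param} are assumed, $A\geq1$ is an arbitrary constant, and the estimates are uniform in $\rho_0\in S^*M$ and in $t$ as $\hbar\to0$.

\begin{theo}\label{t:main}
For $1\le t\le A|\log\hbar|$, one has
$$\IE\,F(t)=\hbar^{o(1)}\Big(D(t)+\frac{\hbar^2}{w}\Big).$$
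\end{theo}

For a coherent state on a surface of curvature $-1$, this reads
$$\IE\,F(t)=\hbar^{o(1)}\Big(\min\Big(1,\frac{\sqrt\hbar}{\eps}\,e^{-t}\Big)+\hbar^{3/2}\Big).$$
The exponential decay then lasts from $t=(a-\frac12)L$ to $t=(a+1)L$. In general, $\eps$ affects the prefactor but not the rate $\Lambda$, and the covariance of $V$ affects neither at this level of precision. The prediction of~\cite{JP} thus holds as stated in constant curvature. In variable curvature it has to be corrected as proposed in~\cite{STB}. By Weyl's law, $w/\hbar^2$ is the order of the number of eigenvalues in the energy range of $\psi_\hbar$. The strong perturbations $\eps\gg\sqrt\hbar$ of~\cite{ER} are covered by taking $b<a<1/2$.

The next theorem concerns the echo $F_0$, in which one of the two evolutions is not random.

\begin{theo}\label{t:peres}
\begin{enumerate}
\item Fix $0\le\tau_0<a/U_+$. For $1\le t\le t_1+\tau_0|\log\hbar|$, one has $\IE F_0(t)\le\hbar^{o(1)}D(t)$. If $a>1/2$, which is always the case for coherent states, then
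$$\IE\,F_0(t)=\hbar^{o(1)}D(t).$$
\item There is $A_0$, depending only on $M$, such that $\|\varrho(t)\|=\hbar^{2+o(1)}/w$ for $A_0|\log\hbar|\le t\le A|\log\hbar|$. In particular $\IE F_0(t)\le\hbar^{2+o(1)}/w$ at these times.
\end{enumerate}
\end{theo}

The Lyapunov exponent itself governs the von Neumann entropy. This gives the law of Zurek and Paz for static noise.

\begin{theo}\label{t:entropy}
For $t_1\le t\le A|\log\hbar|$, one has
$$-\Tr\big(\varrho(t)\log\varrho(t)\big)=\min\Big\{\lambda(t-t_1)-\log D(t_1),\ \log\frac{w}{\hbar^2}\Big\}+o(|\log\hbar|).$$
\end{theo}

It is in fact enough to average over finitely many coupling constants, as in~\cite{ER}.

\begin{theo}\label{t:finite}
Let $n>1+4/(1-a)$ and let $V_1,\dots,V_n$ be independent copies of $V$. Write $V_\omega=\sum\omega_kV_k$, and let $\overline F(t)$ be the average of $|\la u_{V_\omega}(t),u_{V_{\omega'}}(t)\ra|^2$ over $\omega,\omega'\in(-1,1)^n$. Let $\delta_0>0$. For $\hbar$ small and each $t\in[1,A|\log\hbar|]$, one has with probability at least $1-\hbar^{\delta_0/4}$
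$$\hbar^{\delta_0}\le\frac{\overline F(t)}{D(t)+\hbar^2/w}\le\hbar^{-\delta_0}.$$
\end{theo}

\begin{rema}
The description of $F_0$ is less complete than that of $F$. Between the two ranges of Theorem~\ref{t:peres} we only have $\IE F_0\le(\IE F)^{1/2}$, and we prove no lower bound for $\IE F_0$ when $a\le1/2$ or at saturation. We also do not treat $\eps\ge w$, or times much longer than $|\log\hbar|$.
\end{rema}

\subsection{Outline of the proof}

On the universal cover, the solution is a WKB state carried by a thin arc of the circle of radius $t$ around $y_0$. We cut this arc into cells of size $\ell$. The main step is to show that, after averaging over $V$, the cells contribute incoherently up to a factor $\hbar^{o(1)}$. This is a substitute for the diagonal approximation of~\cite{JP}. Distinct geodesics can see almost the same potential, as the pairs of Sieber and Richter~\cite{SR} do. We show that \emph{every} geodesic has only subexponentially many such partners. We also show that moving its endpoint changes the integral of $V$, however the geodesic intersects itself.

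The overlap of two solutions then has two parts. The overlap on the cover gives $D(t)$. The other part comes from distinct sheets of the wave front which almost coincide in $M$. We bound it by $\hbar^2/w$ by counting the intersections at small angle of large circles.

\subsection{Organization of the article}

Section~\ref{s:geom} collects the geometric facts that we need. In section~\ref{s:average} we deduce the theorems from three propositions. These are proved in section~\ref{s:decoh} (decoherence), section~\ref{s:rec} (recurrences) and appendix~\ref{a:wkb} (WKB approximation).

\section{Geometric and dynamical preliminaries}\label{s:geom}

\subsection{Conventions}\label{ss:conv}

We write $X\asymp Y$ when $X/Y$ is bounded above and below. We fix a small $\delta>0$, which will tend to $0$ after $\hbar$. We write $X\preceq Y$ if $X\le\hbar^{-C\delta}Y$ for $\hbar$ small, with $C$ independent of $\delta$. Powers of $L$ are absorbed by this notation.

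Let $\cH$ be the Cameron--Martin space of $V$, with norm $\|f\|_\cH^2=\sum c_n^{-2}\la f,e_n\ra^2$. Choose $k=k(\hbar)\to\infty$ so slowly that $\IE\|V\|_{H^k}^2\le L^{1/2}$. Fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and set
$$\zeta(V):=\chi\big(\|V\|^2_{H^k}/L^2\big).$$
By the Gaussian tail bound, $\zeta(V)=1$ outside an event of probability $O(e^{-cL^{3/2}})=O(\hbar^\infty)$. On $\supp\zeta$, each fixed $C^m$ norm of $V$ is $O(L)$. Unit vectors of $\cH$ satisfy $\|f\|_{H^k}\le L^{1/4}$.

Let $\pi:\tM\to M$ be the universal cover, $d$ its distance and $\Gamma$ the deck group. Fix $\iota\in(0,1/4)$ with $d(x,\gamma x)\ge4\iota$ for all $x$ and all $\gamma\ne e$. For compactly supported $v$, we write $\pi_*v=\sum_\gamma v\circ\gamma$. A function of $x,y\in\tM$ with $d(x,y)=O(L)$, and possibly of $V\in\supp\zeta$ and of other variables, is called \emph{tame} if it and each of its derivatives is bounded by a power of $L$. Derivatives in $x,y$ are covariant, derivatives in $V$ are taken along unit vectors of $\cH$, and $t$ is only a parameter. For instance, $\zeta$ is tame.

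\subsection{Jacobi fields}

In polar coordinates $(r,\theta)$ centered at $y\in\tM$, the metric at $x$ is $dr^2+j(x,y)^2d\theta^2$, and $j(x,y)=j(y,x)$. Set $J:=\max(1,j)$. The function $\partial_rj/j$ solves the Riccati equation and approaches $U^u$ exponentially fast. Hence $J(x,y)\asymp J^u_r(\rho)$, where $\rho$ is the unit covector at $y$ pointing to $x$. Since $U^u$ is H\"older continuous, this gives the standard estimates
\begin{equation}\label{e:dist}
J(x,y)\asymp J(x,z)J(z,y)\ \text{ if }z\in[y,x],\qquad J(x,y)\asymp J(x',y)\ \text{ if }d(x,x')\le C .
\end{equation}
We check in paragraph~\ref{ss:traj} that $r^2$ and $\log(j/r)$ are tame. As $d\theta=j^{-1}\star dr$, it follows that, for $1/2\le r=O(L)$,
\begin{equation}\label{e:dtheta}
|\nabla^k\theta|\le L^{C_k}/j\qquad(k\ge1).
\end{equation}

\begin{lemm}\label{l:circles}
Let $r=d(x,y)$ and $r'=d(x,y')$, where $d(y,y')\ge2\iota$ and $|r-r'|\le\iota$. Let $\vartheta\in[0,\pi]$ be the angle at $x$ between $y$ and $y'$. Then $\vartheta\ge c/J(x,y)$. If moreover $1/2\le r,r'=O(L)$, then
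$$|\nabla_x^k(r-r')|\le L^{C_k}\vartheta\qquad(k\ge1).$$
\end{lemm}

\begin{proof}
Move a point $z$ from $y$ to $y'$, first along an arc of angle $\vartheta$ of the circle centered at $x$, and then radially. The arc has length at least $\iota$, and $\vartheta=\int_{\rm arc}j(x,z)^{-1}|dz|$. With \eqref{e:dist}, this gives the first claim. The derivative of $d(\cdot,z)$ with respect to $z$ in a unit direction is $-\cos(\theta_z(\cdot)-{\rm const})$, where $\theta_z$ is the polar angle centered at $z$. By \eqref{e:dtheta}, its derivatives of order $k\ge1$ at $x$ are $O(L^{C_k}/j(x,z))$. Integrating along the path bounds $|\nabla^k_x(r-r')|$ by $L^{C_k}(\vartheta+1/J(x,y))$.
\end{proof}

From now on we fix a lift of $\rho_0$, and $(r,\theta)$ are the polar coordinates centered at $y_0$, with $\theta=0$ in the direction $\eta_0$. We write $j(x)=j(x,y_0)$ and $J_t(\theta)=J^u_t(y_0,\theta)$.

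\subsection{Pressure}\label{ss:pressure}

The function $\sP$ is convex, analytic and strictly decreasing, with $\sP(1)=0$ and $\sP'(1)=-\lambda$~\cite{BR,PP}. Thus $0<\Lambda\le\lambda$. Equality holds exactly when $\sP$ is affine, and then the topological entropy $\sP(0)$ equals the Liouville entropy $\lambda$. By Katok's theorem~\cite{Ka}, this forces the curvature to be constant. The converse is clear.

\begin{lemm}\label{l:pressure}
Let $q\in\IR$, $\tau\ge0$ and $I=\{|\theta|\le1/J_\tau(0)\}$. For $t\le\tau$, one has $J_t\asymp J_t(0)$ on $I$. For $t\ge\tau$, one has
$$\int_IJ_t(\theta)^{-q}\,d\theta\asymp J_\tau(0)^{-1-q}\,e^{\sP(1+q)(t-\tau)} .$$
\end{lemm}

\begin{proof}
Let $I(t,\theta)$ be the interval of center $\theta$ and radius $1/J_t(\theta)$. Any fixed dilate of it lies between $I(t+C,\theta)$ and $I(t-C,\theta)$. By \eqref{e:dist}, the same is true of the set of directions of the rays from $y_0$ which meet a ball of fixed radius centered at the point $(t,\theta)$. Hence $J_t\asymp J_t(\theta)$ on $I(t,\theta)$, which gives the first claim. Mohsen's shadow lemma~\cite[Lemma 3.10]{PPS}, applied to the Patterson density of the potential $-(1+q)U^u$, provides a measure $\mu$ on the circle such that
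$$\mu(I(t,\theta))\asymp J_t(\theta)^{-1-q}e^{-\sP(1+q)t}\qquad(t\ge0).$$
Cover $I$ by intervals $I(t,\theta_i)$, $\theta_i\in I$, with multiplicity at most two. They lie in a fixed dilate of $I$, and each has a fixed proportion of its length in $I$. The integral is therefore comparable to $\sum_iJ_t(\theta_i)^{-1-q}\asymp e^{\sP(1+q)t}\mu(I)$.
\end{proof}

\subsection{Equidistribution of large circles}

The following lemma is only used for Theorem~\ref{t:peres}(2). Integrals over $S^*M$ are taken with respect to the Liouville probability measure.

\begin{lemm}\label{l:mixing}
There is $A_0$ with the following property. If $r\ge A_0L-1$, if $I$ is an interval with $|I|\ge\hbar$, and if $f\ge0$ satisfies $\|f\|_{C^1(S^*M)}=O(\hbar^{-1})$, then
$$\int_If(G^r(y_0,\theta))\,d\theta\le C|I|\int_{S^*M}f+O(\hbar^9).$$
\end{lemm}

\begin{proof}
Let $\kappa=\hbar^{10}$. Take $0\le f_1\le1$ equal to $1$ on the $\kappa$-neighborhood of the arc $\{y_0\}\times I$, supported in its $2\kappa$-neighborhood, with $\|f_1\|_{C^1}\le C/\kappa$. The weak stable foliation is $C^1$~\cite{HP} and transverse to the arc, and distances in its leaves are expanded by a bounded factor in the future. Hence
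$$c\kappa^2\int_If(G^r(y_0,\theta))\,d\theta\le\int_{S^*M}f_1\cdot f\circ G^r+C\kappa^3\|f\|_{C^1}.$$
By exponential mixing for $C^1$ observables~\cite{Do,Li}, the integral on the right is at most $C\kappa^2|I|\int f+Ce^{-cr}\|f_1\|_{C^1}\|f\|_{C^1}$.
\end{proof}

\section{Averaging over the potential}\label{s:average}

\subsection{Three propositions}

Fix $t\in[1,AL]$, and consider the following regions and measures on $\tM$:
$$\Omega:=\{|r-t|,|\theta|\le\hbar^{-\delta}w\},\qquad\Omega_-:=\{|r-t|,|\theta|\le\hbar^{\delta}w\},$$
$$\fm:=w^{-2}\mathbf 1_\Omega\,dr\,d\theta,\qquad\fm_-:=w^{-2}\mathbf 1_{\Omega_-}\,dr\,d\theta .$$
For a function $f$ on $M$, let $I_x(f)$ be the mean value of $f\circ\pi$ on the geodesic segment $[y_0,x]$.

\begin{prop}\label{p:wkb}
One has $\|\zeta(V)u_V(t)-\pi_*v_V\|_{L^2(M)}\le\hbar^{10}$, where $v_V$ is supported in $\Omega$ and
\begin{equation}\label{e:wkb}
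v_V=\frac{e^{iS_V/\hbar}}{w\sqrt j}\,\beta_V,\qquad S_V(x)=\frac{r^2}{2t}-t\eps I_x(V)+\eps^2R_V(x),
\end{equation}
$$\beta_V(x)=\zeta(V)\,B_V\Big(x,\frac{r-t}w,\frac\theta w\Big).$$
The functions $R_V$, $B_V$ and $\frac w\eps(B_V-B_0)$ are tame, and $|\beta_0|\ge L^{-C}$ on $\Omega_-$.
\end{prop}

More generally, we call \emph{admissible} any function of the form \eqref{e:wkb}, with the same phase, whose amplitude $\beta_V(x)$ is supported in $\{x\in\Omega,\ V\in\supp\zeta\}$ and is a tame function of $V$, uniformly in $x$. No regularity in $x$ is required.

Cover $\tM$, with bounded multiplicity, by balls $Q$ of radius $\ell$. Take a subordinate partition of unity with $|\nabla^k\chi_Q|\le C_k\ell^{-k}$. The balls which meet $\Omega$ are called \emph{cells}; there are $O(\hbar^{-C})$ of them. We set $p_Q:=\fm(Q)$. Every admissible $v$ satisfies $\int_Q|v_V|^2\preceq p_Q$.

\begin{prop}\label{p:decoh}
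Let $v$ be admissible. For each cell, let $\mu_Q$ be a deterministic complex measure on $Q$, of total variation $O(\hbar^{-C})$. Then
$$\IE\Big|\sum_Q\int v_V\,d\mu_Q\Big|^2\preceq\sum_Q\IE\Big|\int v_V\,d\mu_Q\Big|^2+O(\hbar^\infty).$$
If $V$ is replaced by $V_*+\varsigma V$, with $V_*$ deterministic and $\ell^{1/2}\le\varsigma\le C$, the same holds with an additional factor $\varsigma^{-2}$ on the right, uniformly in $V_*$ and $\varsigma$.
\end{prop}

\begin{prop}\label{p:rec}
There is a deterministic set $\cA$ of triples $(Q,Q',\gamma)$ with $\gamma\ne e$, invariant under $(Q,Q',\gamma)\mapsto(Q',Q,\gamma^{-1})$, with the following properties.
\begin{enumerate}
\item If $\gamma\neq e$ and $(Q,Q',\gamma)\notin\cA$, the waves of proposition~\ref{p:wkb} satisfy
$$\la\chi_Qv_V,(\chi_{Q'}v_{V'})\circ\gamma^{-1}\ra=O(\hbar^\infty),$$
uniformly over all potentials $V,V'$.
\item $\sum_{\cA}p_Qp_{Q'}\preceq\hbar^2/w$.
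\item If $\tau_0<a/U_+$, $t\le t_1+\tau_0L$ and $\delta$ is small enough, then $\cA$ is empty.
\item If $t\ge A_0L$, then $\sum_{(Q',\gamma):(Q,Q',\gamma)\in\cA}p_{Q'}\preceq\hbar^2/w$ for every $Q$.
\end{enumerate}
\end{prop}

The function $D$ enters as the probability that two classical particles of the packet lie within distance $\ell$ of each other in $\tM$.

\begin{lemm}\label{l:classical}
One has
$$\sum_Qp_Q^2\preceq D(t)\preceq\iint_{d(x,x')\le\hbar^\delta\ell}d\fm_-(x)\,d\fm_-(x').$$
\end{lemm}

\begin{proof}
By \eqref{e:dist}, a small ball $B(x,\kappa)$ is comparable to a rectangle of sides $\kappa$ and $\kappa/j(x)$ in the coordinates $(r,\theta)$. Thus
\begin{equation}\label{e:pQ}
p_Q\preceq p(x):=\min\Big(1,\frac\ell w\Big)\min\Big(1,\frac{\ell}{wj(x)}\Big)\qquad(x\in Q),
\end{equation}
and $p(x)\preceq\fm_-(B(x,\hbar^\delta\ell))$ for $x\in\Omega_-$. It remains to compare $\int p\,d\fm$ and $\int p\,d\fm_-$ with $D(t)$. Define $\tau$ by $1/J_\tau(0)=\hbar^{\mp\delta}w$, so that $|\tau-t_1|\le C\delta L$, and apply lemma~\ref{l:pressure} with $q=1$. For $t\le\tau$ we obtain the first line of \eqref{e:D}, up to a factor $\hbar^{O(\delta)}$. For $t\ge\tau$ we have $wj\ge c\hbar^\delta\ge\ell$ on the region of integration, and we obtain the second line. The two lines agree up to $\hbar^{O(\delta)}$ when $t$ is between $\tau$ and $t_1$.
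\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:main}

By proposition~\ref{p:wkb}, $\IE F=\IE|m_0+m_1|^2+O(\hbar^{10})$, where
$$m_0:=\la v_V,v_{V'}\ra_{L^2(\tM)},\qquad m_1:=\sum_{\gamma\ne e}\la v_V,v_{V'}\circ\gamma^{-1}\ra_{L^2(\tM)} .$$

\subsubsection{Upper bounds}
Condition on $V'$ and apply proposition~\ref{p:decoh} with $d\mu_Q=\chi_Q\overline{v_{V'}}\,dx$. Since $D\ge\hbar^C$, we get
\begin{equation}\label{e:m0}
\IE|m_0|^2\preceq\sum_Qp_Q^2+O(\hbar^\infty)\preceq D(t).
\end{equation}
For $m_1$ we apply the proposition twice, first conditionally on $V'$ and then, for each $Q$, conditionally on $V$. Given $Q$ and $Q'$, at most one $\gamma$ satisfies $Q\cap\gamma Q'\neq\emptyset$. By proposition~\ref{p:rec}(1) and (2),
\begin{equation}\label{e:m1}
\IE|m_1|^2\preceq\sum_{Q,Q',\gamma\ne e}\IE\big|\la\chi_Qv_V,(\chi_{Q'}v_{V'})\circ\gamma^{-1}\ra\big|^2+O(\hbar^\infty)\preceq\frac{\hbar^2}{w}.
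\end{equation}

\subsubsection{Lower bounds}
A direct computation gives $\|(P_0-\frac12)\psi_\hbar\|\le Cw$. By conservation of energy,
\begin{equation}\label{e:energy}
\|(P_0-\tfrac12)u_V(t)\|\le Cw+2\eps\|V\|_\infty .
\end{equation}
The spectral projector $\Pi_0$ of $P_0$ on $[\frac12-Lw,\frac12+Lw]$ therefore satisfies $\Tr\Pi_0\varrho=1-o(1)$. Its rank is $O(Lw/\hbar^2)$, by Weyl's law with its $O(\hbar^{-1})$ remainder. The Cauchy--Schwarz inequality gives
\begin{equation}\label{e:floor}
\hbar^2/w\preceq\Tr\varrho^2=\IE F .
\end{equation}
Next, by independence, $\IE|m_0|^2=\iint|\IE\,v_V(x)\overline{v_V(x')}|^2dx\,dx'$. Let $x,x'\in\Omega_-$ with $d(x,x')\le\hbar^\delta\ell$. The values of $(S_V-S_0)/\hbar$ at $x$ and $x'$ differ by $O(L^C\hbar^\delta)$, and $B_V=B_0(1+o(1))$ at both points. Hence
$$v_V(x)\overline{v_V(x')}=\zeta(V)^2\,v_0(x)\overline{v_0(x')}\,(1+o(1)).$$
As $|v_0|^2dx\ge L^{-C}\fm_-$, lemma~\ref{l:classical} yields
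\begin{equation}\label{e:m0low}
D(t)\preceq\IE|m_0|^2 .
\end{equation}
By \eqref{e:m1} and \eqref{e:floor}, $\IE|m_0|^2\le2\IE F+2\IE|m_1|^2+O(\hbar^{10})\preceq\IE F$. We have shown that $\IE F\preceq D+\hbar^2/w\preceq\IE F$, and we conclude by letting $\delta\to0$. \qed

\subsection{Proof of Theorem~\ref{t:peres}}

(1) Take $V'=0$ in the definition of $m_0$ and $m_1$. By proposition~\ref{p:rec}(1) and (3), $m_1=O(\hbar^\infty)$. In this range of times $D(t)\ge\hbar^2$, because $\Lambda\le U_+$. The upper bound thus follows from the proof of \eqref{e:m0}.

Suppose that $a>1/2$, and set $c_0=\min(a-b,2a-1)>0$ and
$$\hat v_V(x):=\zeta(V)\,v_0(x)\,e^{-itI_x(V)/\ell}.$$
The amplitude of $v_V-\hat v_V$ is $\zeta(V)(B_V-B_0e^{-i\eps^2R_V/\hbar})$, so $\hbar^{-c_0}(v-\hat v)$ is admissible. As in \eqref{e:m0}, we get $\IE|\la v_V-\hat v_V,v_0\ra|^2\preceq\hbar^{2c_0}D(t)$. The main term is a Gaussian integral:
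$$\IE|\la\hat v_V,v_0\ra|^2=\iint|v_0(x)|^2|v_0(x')|^2\exp\Big(-\frac{t^2\sigma(x,x')^2}{2\ell^2}\Big)dx\,dx'+O(\hbar^\infty),$$
where
\begin{equation}\label{e:sigma}
\sigma(x,x'):=\big(\IE|I_x(V)-I_{x'}(V)|^2\big)^{1/2}=\max_{\|f\|_\cH=1}\big(I_x(f)-I_{x'}(f)\big)\le Cd(x,x').
\end{equation}
The last inequality follows from the convexity of the distance in $\tM$. The integrand above is nonnegative, so we may restrict it to $d(x,x')\le\hbar^\delta\ell$. Lemma~\ref{l:classical} then gives $D(t)\preceq\IE|\la\hat v_V,v_0\ra|^2$. For $\delta$ small compared with $c_0$, the lower bound follows.

(2) The lower bound follows from $\|\varrho\|\ge\Tr\varrho^2$ and \eqref{e:floor}. For a unit vector $\phi\in L^2(M)$, proposition~\ref{p:decoh} gives
$$\la\varrho\phi,\phi\ra\preceq\IE\sum_Q|\la\pi_*(\chi_Qv_V),\phi\ra|^2+O(\hbar^{10}).$$
The sum is at most the norm of the Gram matrix of the vectors $\pi_*(\chi_Qv_V)$. Its entries are $\preceq\sqrt{p_Qp_{Q'}}$. They are $O(\hbar^\infty)$ unless $Q\cap Q'\ne\emptyset$ or $(Q,Q',\gamma)\in\cA$ for some $\gamma$. If $A_0$ is large, every $p_{Q'}$ is at most $\hbar^2$, by \eqref{e:pQ}. Schur's test with the weights $\sqrt{p_Q}$ and proposition~\ref{p:rec}(4) show that the norm is $\preceq\hbar^2/w$. \qed

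\subsection{Proof of Theorem~\ref{t:entropy}}

Set $\cN_1:=e^{\lambda(t-t_1)}/D(t_1)$ and $\cN:=\min(\cN_1,w/\hbar^2)$. We must show that the entropy is $\log\cN+o(L)$. Fix $0<\delta'<a-b$, and take $\delta$ much smaller. Let $\cT$ be the set of cells at whose center
$$|\log(wj)-\lambda(t-t_1)|\le\delta'L .$$
By lemma~\ref{l:pressure}, $\int(wj)^{-q}d\fm\preceq e^{(-\lambda q+Cq^2)(t-t_1)}$ for $|q|\le1$. Markov's inequality, with $q$ small and of either sign, gives $\sum_{Q\notin\cT}p_Q\preceq\hbar^{c(\delta')}$ with $c(\delta')>0$. For $Q\in\cT$ we have $p_Q\preceq\hbar^{-\delta'}/\cN_1$, by \eqref{e:pQ}. Each cell has measure comparable to $\ell^2/j$ for $dr\,d\theta$, and all cells lie in a region where $|r-t|\preceq\max(w,\ell)$ and $|\theta|\preceq w$. Hence $\#\cT\preceq\hbar^{-\delta'}\cN_1$.

Apply proposition~\ref{p:decoh} to Dirac masses on a fiber of $\pi$, and integrate over $M$. For any admissible $v$ and any set $\mathcal Q$ of cells, this gives
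\begin{equation}\label{e:mass}
\IE\Big\|\pi_*\sum_{Q\in\mathcal Q}\chi_Qv_V\Big\|^2\preceq\sum_{Q\in\mathcal Q}p_Q+O(\hbar^\infty).
\end{equation}
So $u^\cT_V:=\pi_*\sum_{Q\in\cT}\chi_Qv_V$ satisfies $\IE\|u_V-u_V^\cT\|^2=o(1)$. Its mean state $\varrho^\cT$ differs from $\varrho$ by $o(1)$ in trace norm.

\subsubsection{Lower bound}
The proofs of \eqref{e:m0} and \eqref{e:m1}, restricted to $\cT$, give $\Tr(\varrho^\cT)^2\preceq\hbar^{-\delta'}/\cN$. Let $\Pi$ be the spectral projector of $\varrho$ on the eigenvalues larger than $\hbar^{-2\delta'}/\cN$. Its rank is at most $\hbar^{2\delta'}\cN$. By Cauchy--Schwarz, $\Tr\Pi\varrho^\cT\preceq\hbar^{\delta'/2}$, and so $\Tr\Pi\varrho=o(1)$. The entropy is therefore at least $\log\cN-2\delta'L-o(L)$.

\subsubsection{Upper bound}
Partition $\tM$ into the Voronoi regions of a maximal $\hbar^{\delta'}\ell$-separated set $\{x_i\}$. On the region of $x_i$, set $\hat v_V:=\zeta(V)\,v_0\,e^{i(S_V-S_0)(x_i)/\hbar}$. Then $\hbar^{-\delta'}(v-\hat v)$ is admissible. By \eqref{e:mass}, $u_V$ is $o(1)$-close in mean square to $\pi_*\sum_{Q\in\cT}\chi_Q\hat v_V$. This function lies in a deterministic space of dimension $\preceq\hbar^{-3\delta'}\cN_1$.

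Let $\varrho_1\ge\varrho_2\ge\dots$ be the eigenvalues of $\varrho$. Using either the space just found or the range of $\Pi_0$, we see that $\alpha:=\sum_{n>\hbar^{-4\delta'}\cN}\varrho_n=o(1)$. By \eqref{e:energy}, $\Tr\varrho P_0\le C$. The min-max principle and Weyl's law then give $\sum n\varrho_n\le C\hbar^{-2}$. A probability measure of mean $m$ on the positive integers has entropy at most $1+\log m$. Hence the entropy of $\varrho$ is at most
$$\log2+\log(\hbar^{-4\delta'}\cN)+\alpha\big(1+\log(C\hbar^{-2}/\alpha)\big)=\log\cN+4\delta'L+o(L).$$
We conclude by letting $\delta'\to0$. \qed

\subsection{Proof of Theorem~\ref{t:finite}}

Define $m_0$ and $m_1$ using the potentials $V_\omega$ and $V_{\omega'}$, and denote by a bar the average over $(\omega,\omega')$. Let $\varsigma=\operatorname{dist}(\omega,\IR\omega')$ and $\varsigma'=\operatorname{dist}(\omega',\IR\omega)$. Conditionally on $V_{\omega'}$, the potential $V_\omega$ has the law of $V_*+\varsigma V$ for some $V_*$, and symmetrically. So \eqref{e:m0} and \eqref{e:m1} hold with an additional factor $(\varsigma\varsigma')^{-2}$ when $\varsigma,\varsigma'\ge\ell^{1/2}$. The set $\{\varsigma\le x\}$ has measure $O(x^{n-1})$ and $n-1>4$, so this factor is integrable. The remaining pairs have measure $O(\ell^{(n-1)/2})=O(\hbar^2)$, and there we use $|m_0|\preceq1$ and $|m_0+m_1|\le2$. By Markov's inequality,
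$$\overline{|m_0|^2}\le\hbar^{-\delta_0/2}(D+\hbar^2/w),\qquad\overline{|m_1|^2}\le\hbar^{-\delta_0/2}\hbar^2/w,$$
outside an event of probability $\preceq\hbar^{\delta_0/2}$. With probability $1-O(\hbar^\infty)$, we also have $\zeta(V_\omega)=1$ for all $\omega$. The proofs of \eqref{e:floor} and \eqref{e:m0low} apply to any law on $\{\zeta=1\}$, so that $\hbar^2/w\preceq\overline F$ and $D\preceq\overline{|m_0|^2}$. We conclude as in paragraph~\ref{ss:main}. \qed

\section{Decoherence between geodesics}\label{s:decoh}

In this section we prove proposition~\ref{p:decoh}. The point is to show that the pseudodistance $\sigma$ of \eqref{e:sigma} separates the points of $\Omega$, with few exceptions.

\subsection{Separation of geodesics by the potential}

We use test functions which oscillate on scales $L^{-C}$. Suppose that $\|f\|_{C^4}\le L^{C}$, and let $\tilde f$ be the projection of $f$ on the first $L^{C'}$ eigenfunctions. Sobolev's inequality, Weyl's law and the lower bound in \eqref{e:V} give
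\begin{equation}\label{e:test}
\|f-\tilde f\|_{C^1}=O(L^{C-C'/2}),\qquad\|\tilde f\|_\cH\le\hbar^{-o(1)} .
\end{equation}
Here $C'$ may be any fixed constant.

\begin{lemm}\label{l:near}
If $x,x'\in\Omega$ and $d(x,x')\le3\hbar^\delta$, then $\sigma(x,x')\ge\hbar^{\delta}d(x,x')$.
\end{lemm}

\begin{proof}
Let $c:[0,r]\to M$ be the projection of $[y_0,x]$, parametrized by arclength. Let $Y$ be the Jacobi field along $c$ such that $Y(0)=0$ and $Y(r)$ is the unit vector pointing from $x$ to $x'$. It is bounded, together with its first two derivatives. The derivative of $I_x(f)$ in the direction of $x'$ is $r^{-1}\int_0^rdf(Y)\,d\tau$. We construct a test function for which only the endpoint contributes to this integral.

Take normal coordinates $z$ on the ball of radius $L^{-2}$ centered at $c(r)$. The geodesic meets this ball in $O(L)$ arcs, and on each of them its direction varies by $O(L^{-2})$. For $c_1>0$ small, there is therefore a unit vector $\xi$ such that $|\xi\cdot Y(r)|\ge1/2$ and $|\xi\cdot\dot c|\ge c_1/L$ on all the arcs. Set $f=\chi_1e^{i\nu\xi\cdot z}$, with $\chi_1(z)=\chi(2L^2|z|)$. Along $c$,
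$$df(Y)=\chi_1\frac{\xi\cdot Y}{\xi\cdot\dot c}\,\frac{d}{d\tau}e^{i\nu\xi\cdot c}+d\chi_1(Y)\,e^{i\nu\xi\cdot c}.$$
Integrate the first term by parts twice and the second one once. Since $Y(0)=0$, we obtain
$$\int_0^rdf(Y)\,d\tau=\frac{\xi\cdot Y(r)}{\xi\cdot\dot c(r)}+O(L^C/\nu),$$
with $C$ independent of $\nu$. For $\nu=L^{C+1}$, the real part has absolute value at least $1/3$. Apply \eqref{e:test} to $\operatorname{Re}f$ and normalize. We obtain a unit vector $f_1\in\cH$ such that the derivative of $I_x(f_1)$ in the direction of $x'$ is at least $\hbar^{\delta/2}$. As $x\mapsto I_x(f_1)$ is tame (paragraph~\ref{ss:traj}), Taylor's formula gives $\sigma(x,x')\ge\hbar^{\delta/2}d(x,x')-L^Cd(x,x')^2$.
\end{proof}

\begin{lemm}\label{l:far}
For every $x\in\Omega$, the set $\{x'\in\Omega:\sigma(x,x')\le\hbar^{\delta/2}\}$ can be covered by $\hbar^{-\delta}$ balls of radius $1$.
\end{lemm}

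\begin{proof}
Let $c$ and $c'$ be the unit speed geodesics from $y_0$ to $x$ and to $x'$. Let $\kappa=L^{-N}$, where $N$ is a large constant. The constants $C$ below do not depend on $N$.

Suppose that a point of $\pi(c')$ is at distance more than $\kappa$ from $\pi(c)$. A nonnegative bump function $f$ of radius $\kappa$ centered there satisfies $I_x(f)=0$ and $I_{x'}(f)\ge\kappa/(CL)$. By \eqref{e:test}, $\sigma(x,x')\ge\hbar^{o(1)}$. So, for $x'$ in our set and $\hbar$ small, $c'$ lies in the $\kappa$-neighborhood of $\Gamma c$.

Let $\hat c$ be the segment $c$ extended by $2$ at both ends. A ball of radius $2$ meets at most $CL$ translates $\gamma\hat c$. Any subarc of $c'$ of length $1/2$ thus contains two points, at distance at least $1/(CL)$ from each other, which are $\kappa$-close to the same translate of $c$. It follows that every tangent vector $\dot c'(\tau)$ is $CL\kappa$-close to a unit tangent vector of some $\gamma\hat c$, with one of its two orientations.

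Let $T=(N-2)\log L/C_1$, where $C_1$ bounds the exponential growth rate of $dG^\tau$. Two geodesics with $CL\kappa$-close initial vectors stay within distance $1$ during the time $T$. Consequently, if $c'(\tau)$ lies in a given unit ball, then $c'(\tau+T)$ lies in one of $CL$ unit balls which depend only on that ball and on $c$. We iterate this at most $CL/T$ times, starting from $y_0$. The last incomplete step costs a factor $e^{CT}$. The number of balls needed is at most
$$e^{CT}(CL)^{CL/T}\le\hbar^{-C/(N-2)-o(1)} .$$
This is less than $\hbar^{-\delta}$ if $N$ is large.
\end{proof}

\subsection{Proof of proposition~\ref{p:decoh}}

We treat directly the potential $W=V_*+\varsigma V$. We claim that, for $x,x'\in\Omega$,
\begin{equation}\label{e:decor}
\IE\,v_W(x)\overline{v_W(x')}=O(\hbar^\infty)\quad\text{if}\quad\sigma(x,x')\ge\hbar^{2\delta}d(x,x')\ \text{ and }\ d(x,x')\ge\hbar^{-3\delta}\ell/\varsigma .
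\end{equation}
Let $f$ attain the maximum in \eqref{e:sigma}. Write $V=gf+V^\perp$, where $g$ is a standard Gaussian variable independent of $V^\perp$, and fix $V^\perp$. Let $\varphi(g):=(S_W(x)-S_W(x'))/\hbar$. By \eqref{e:wkb}, on the support of the amplitude,
$$\varphi'=-\frac\varsigma\ell\Big(t\sigma(x,x')+O\big(\eps L^Cd(x,x')\big)\Big),\qquad\varphi^{(k)}=\frac\varsigma\ell\,O\big(\eps L^{C_k}d(x,x')\big)\quad(k\ge2).$$
For $2\delta<a$, we obtain $|\varphi'|\ge\frac12\hbar^{-\delta}$ and $\varphi^{(k)}=O(|\varphi'|)$. The amplitude is a tame and compactly supported function of $g$. Repeated integration by parts in $g$ proves \eqref{e:decor}.

Group the cells into \emph{blocks}, according to the point of a maximal $\hbar^\delta$-separated subset of $\tM$ which is closest to their center. A block has diameter at most $3\hbar^\delta$. Say that two blocks are \emph{linked} if they contain points $x,x'\in\Omega$ with $\sigma(x,x')\le\hbar^\delta$. By \eqref{e:sigma} and lemma~\ref{l:far}, each block is linked to $O(\hbar^{-3\delta})$ blocks. Points of $\Omega$ in blocks which are not linked satisfy the conditions in \eqref{e:decor}, since $c\hbar^\delta\le d(x,x')\le CL$. Writing $Z_Q=\int v_W\,d\mu_Q$, we deduce that
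$$\IE\Big|\sum_QZ_Q\Big|^2\le C\hbar^{-3\delta}\sum_{\mathcal B\text{ block}}\IE\Big|\sum_{Q\in\mathcal B}Z_Q\Big|^2+O(\hbar^\infty).$$
Within a block, lemma~\ref{l:near} and \eqref{e:decor} show that $\IE Z_Q\overline{Z_{Q'}}=O(\hbar^\infty)$ unless $d(Q,Q')\le\hbar^{-3\delta}\ell/\varsigma$. For each $Q$, this leaves $O(\hbar^{-6\delta}\varsigma^{-2})$ cells $Q'$. The proposition follows. \qed

\section{Recurrences of the wave front}\label{s:rec}

We now prove proposition~\ref{p:rec}, which involves no probability. Given $\gamma\ne e$, we denote by $r',\theta',j'$ the functions $r,\theta,j$ composed with $\gamma^{-1}$. We denote by $\vartheta(x)$ the angle at $x$ between $y_0$ and $\gamma y_0$. Set
$$\eps_1:=\max(\eps,\hbar/w),\qquad\text{so that}\qquad\eps_1\le w\quad\text{and}\quad\eps_1\min(\ell,w)=\hbar .$$
We let $\cA$ be the set of triples $(Q,Q',\gamma)$, $\gamma\neq e$, for which there is a point $x_*\in Q\cap\Omega\cap\gamma(Q'\cap\Omega)$ with
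\begin{equation}\label{e:active}
\vartheta(x_*)\le\hbar^{-\delta}\eps,\qquad|r-r'|(x_*)\le\hbar^{-\delta}\eps_1 .
\end{equation}
This set has the required symmetry. Near any point of $\Omega\cap\gamma\Omega$, lemma~\ref{l:circles} gives
\begin{equation}\label{e:angle}
1/j+1/j'\le C\vartheta,\qquad|\nabla^k(r-r')|\le L^{C_k}\vartheta\quad(k\ge1).
\end{equation}
Note that $|\nabla(r-r')|=2\sin(\vartheta/2)$. By Gronwall's lemma, over a distance $O(\ell)$ the angle $\vartheta$ varies by a factor $1+o(1)$, and $r-r'$ varies by $O(\ell\vartheta)$.

\subsection{Nonstationary overlaps}

We prove (1). The overlap is the integral of $e^{i\Phi/\hbar}$, with $\Phi=(r^2-r'^2)/2t$, against an amplitude in which we include the factors $e^{i(S_V-S_0)/\hbar}$ and $e^{-i(S_{V'}-S_0)\circ\gamma^{-1}/\hbar}$. Up to powers of $L$, each derivative of these factors or of the cutoffs costs $1/\ell$, and each derivative of $\beta_V$ or $\beta_{V'}$ costs at most $1/w$. Each derivative of the amplitude thus costs at most $\eps_1/\hbar$. Let $x_*$ be a point where the amplitude does not vanish. As \eqref{e:active} fails, one of three cases occurs.

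If $\vartheta(x_*)\ge\pi/4$, then $\partial_r\Phi=(r-r'\cos\vartheta)/t\ge c$ on $Q$. Each integration by parts along $\partial_r$ gains $\eps_1$.

If $\hbar^{-\delta}\eps<\vartheta(x_*)<\pi/4$, we use the unit field $X=j^{-1}\partial_\theta$. We have $Xr=0$ and $|X\Phi|=r'\sin\vartheta/t\asymp\vartheta$, while $|X^k\Phi|\le L^{C_k}\vartheta$ by \eqref{e:angle}. By \eqref{e:dtheta} and \eqref{e:angle}, the functions $X^kr'$, $X^k\theta$ and $X^k\theta'$ are also $O(L^{C_k}\vartheta)$. So each $X$-derivative of the amplitude only costs $1/\ell+\vartheta/w$. Each integration by parts gains $\eps/\vartheta+\hbar/w=O(\hbar^\delta)$.

If $\vartheta(x_*)\le\hbar^{-\delta}\eps$ and $|r-r'|(x_*)>\hbar^{-\delta}\eps_1$, then $\vartheta\le2|r-r'|$ on $Q$. Hence $|\partial_r\Phi|\asymp|r-r'|/t$ and $|\partial_r^k\Phi|\le L^{C_k}|r-r'|$. Each integration by parts along $\partial_r$ gains $\eps_1/|r-r'|=O(\hbar^\delta)$.

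In each case the overlap is $O(\hbar^\infty)$.

\subsection{Counting the almost tangent circles}

We prove (2) and (3). Let $\Gamma_w$ be the set of $\gamma\in\Gamma$ such that $\gamma y_0$ lies within distance $\operatorname{diam}M+1$ of a point $z$ with
\begin{equation}\label{e:cone}
|\theta(z)|\le\hbar^{-\delta}w,\qquad r(z)\le t+1,\qquad J(z,y_0)\ge c\hbar^\delta/w ,
\end{equation}
where $c>0$ is a small constant. Write $J_\gamma=J(\gamma y_0,y_0)$. For $\gamma\in\Gamma_w$, the balls $B(\gamma y_0,\iota)$ are disjoint and lie in $\{|\theta|\le C\hbar^{-\delta}w,\ r\le CL\}$. Each has measure comparable to $1/J_\gamma$ for $dr\,d\theta$. Therefore
\begin{equation}\label{e:sumJ}
\sum_{\gamma\in\Gamma_w}J_\gamma^{-1}\preceq w .
\end{equation}

\begin{lemm}\label{l:split}
Let $\gamma\ne e$ and $x\in\Omega\cap\gamma\Omega$. There are $\gamma_1,\gamma_2\in\Gamma_w$ such that $\gamma=\gamma_1\gamma_2^{-1}$ and, at the point $x$,
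$$j\vartheta\ge cJ_{\gamma_1},\qquad j'\vartheta\ge cJ_{\gamma_2}.$$
\end{lemm}

\begin{proof}
We have $d(y_0,\gamma y_0)\ge4\iota$ and $|r-r'|=o(1)$. By continuity, there are points $z\in[x,y_0]$ and $z'\in[x,\gamma y_0]$, equidistant from $x$, with $d(z,z')=2\iota$. Lemma~\ref{l:circles} gives $\vartheta\ge c/J(x,z)$ and $\vartheta\ge c/J(x,z')$. With $z''=\gamma^{-1}z'$, it follows from \eqref{e:dist} that
$$j\vartheta\ge cJ(z,y_0),\qquad j'\vartheta\ge cJ(z'',y_0).$$
Both $z$ and $z''$ lie in the cone $|\theta|\le\hbar^{-\delta}w$. Their distances to $y_0$ differ by $o(1)$, and $d(z,z'')\ge d(z',z'')-d(z,z')\ge2\iota$. Lemma~\ref{l:circles}, now applied at the vertex $y_0$, shows that both satisfy \eqref{e:cone}. Choose $\gamma_1$ with $d(\gamma_1y_0,z)\le\operatorname{diam}M$, and set $\gamma_2=\gamma^{-1}\gamma_1$. Then $d(\gamma_2y_0,z'')\le\operatorname{diam}M+2\iota$, and \eqref{e:dist} concludes the proof.
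\end{proof}

If $\cA\ne\emptyset$, this lemma and \eqref{e:active} give a point of $\Omega$ where $j\ge c\hbar^{2\delta}/(w\eps)$. On the other hand, the first claim of lemma~\ref{l:pressure} gives $j\preceq w^{-1}e^{U_+\max(t-t_1,0)}$ on $\Omega$. This proves (3).

For (2), let $E_\gamma$ be the union of the sets $Q\cap\Omega$ over the triples of $\cA$ whose last entry is $\gamma$. Given $Q$ and $\gamma$, there are $O(1)$ choices of $Q'$. By \eqref{e:pQ},
$$\sum_\cA p_Qp_{Q'}\preceq\frac{\ell\min(\ell,w)}{w^4}\sum_{\gamma\neq e}\int_{E_\gamma}\frac{dx}{jj'} .$$
We use $(r,r')$ as coordinates. Their Jacobian is $\sin\vartheta$, which vanishes only on the geodesic through $y_0$ and $\gamma y_0$. So $r'$ is monotone on each half of a circle $\{r={\rm const}\}$, and the coordinate map is at most two-to-one. On $E_\gamma$ we have $|r-t|\preceq w$, $|r-r'|\preceq\eps_1$ and $\vartheta\preceq\eps$. Hence
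$$\int_{E_\gamma}\frac{dx}{jj'}\preceq w\,\eps_1\,\eps\,\sup_{E_\gamma}\frac1{(j\vartheta)(j'\vartheta)} .$$
The functions $j,j',\vartheta$ vary by bounded factors on each of the cells involved. By lemma~\ref{l:split} and \eqref{e:sumJ}, the sum over $\gamma$ of the suprema is $\preceq w^2$. Altogether,
$$\sum_\cA p_Qp_{Q'}\preceq\frac{(\ell\eps)\,(\eps_1\min(\ell,w))}{w}=\frac{\hbar^2}w .$$

\subsection{Using the mixing property}

We prove (4). Fix $Q$, and let $3Q$ be the concentric ball of radius $3\ell$. For $s>0$, set
$$\mathcal B_s:=\big\{(x,\xi)\in S^*\tM:\ x\in3Q,\ |r(x)-s|\le2\hbar^{-\delta}\eps_1,\ \angle(\xi,dr)\le2\hbar^{-\delta}\eps\big\}.$$
Let $(Q,Q',\gamma)\in\cA$, and consider a point of $Q'\cap\Omega$ with polar coordinates $(s,\theta)$. Its image under $\gamma$ is within $2\ell$ of the point $x_*$ of \eqref{e:active}. Hence $G^s(y_0,\theta)$ lies in the projection of $\mathcal B_s$ to $S^*M$.

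The $\hbar$-neighborhood of $\mathcal B_s$ has Liouville measure $\preceq\ell\min(\ell,\eps_1)\eps=\hbar\min(\ell,\eps_1)$. By lemma~\ref{l:mixing}, the corresponding angles $\theta$ have measure $\preceq w\hbar\min(\ell,\eps_1)$ for each $s$. Moreover, $\mathcal B_s$ must be nonempty and $|s-t|\le\hbar^{-\delta}w$, so $s$ ranges over an interval of length $\preceq\min(w,\max(\ell,\eps_1))$. As the cells have bounded overlap,
$$\sum p_{Q'}\preceq\frac\hbar w\,\min(\ell,\eps_1)\min\big(w,\max(\ell,\eps_1)\big)=\frac{\hbar^2}w .$$
This completes the proof of proposition~\ref{p:rec}. \qed

\appendix

\section{The WKB approximation for logarithmic times}\label{a:wkb}

We prove proposition~\ref{p:wkb} by constructing a parametrix on the universal cover, as B\'erard did for the wave equation~\cite{Be}. The construction is classical, but we need to control its dependence on the potential. Throughout, $V\in\supp\zeta$ and $0<t\le AL$.

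\subsection{Trajectories with prescribed endpoints}\label{ss:traj}

Let $W=t^2\eps V\circ\pi$. For $r=d(x,y)=O(L)$, consider the boundary value problem
$$\nabla_{\dot c}\dot c=-\nabla W(c),\qquad c(0)=y,\quad c(1)=x .$$
Write $c(\tau)=\exp_{c_*(\tau)}Z(\tau)$, where $c_*$ is the geodesic with these endpoints, or with nearby ones. In a parallel frame the equation becomes $\ddot Z=\mathcal F(\tau,Z,\dot Z,W)$. For $|Z|,|\dot Z|\le1$, the derivatives of $\mathcal F$ are bounded by powers of $L$. The linearization at $Z=0$, $W=0$ is $\ddot Z-\mathcal RZ$, where $\mathcal R$ is diagonal with entries in $[0,CL^2]$, because the curvature is negative. By the maximum principle,
$$\|Z\|_{C^2}\le CL^2\big(\|\ddot Z-\mathcal RZ\|_{C^0}+|Z(0)|+|Z(1)|\big).$$
Since $\|W\|_{C^m}=O(\eps L^3)$ for every $m$, the contraction principle gives a unique solution in a ball of radius $L^{-C}$, and this solution is $\eps L^C$-close to the geodesic from $y$ to $x$. It depends smoothly on $(x,y,W)$. Each of its derivatives in these variables solves the linearized problem, with data which are polynomial in the lower order derivatives. By induction, all of them are bounded by powers of $L$. By uniqueness, an initial piece of a solution is, after rescaling, the solution for the corresponding time and endpoints.

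Let $S(t,x,y)=t^{-1}\int_0^1(\frac12|\dot c|^2-W(c))\,d\tau$. It solves $\partial_tS+\frac12|\nabla_xS|^2+\eps V=0$, and $\nabla_xS$ is the final velocity of the trajectory $\tau\mapsto c(\tau/t)$. The derivative of $tS$ in $W$ in a direction $f$ is $-\int_0^1f(c)\,d\tau$. Taylor's formula in $W$ therefore gives
\begin{equation}\label{e:action}
S=\frac{r^2}{2t}+\eps S_1,\qquad S_1=-tI_{x,y}(V)+\eps R_V(x,y),
\end{equation}
where $I_{x,y}$ is the mean value on $[y,x]$, and where $r^2$, $I_{x,y}(V)$ and $R_V$ are tame.

Set $\Theta=j/r$. The function $\Delta_x(r^2/2)-2=r\partial_r\log\Theta$ is tame and vanishes on the diagonal. Integrating it along the geodesic from $y$ to $x$, against $d\tau/\tau$, shows that $\log\Theta$ is tame.

\subsection{The parametrix}

Let
$$K(t,x,y)=\frac{e^{iS/\hbar}}{2\pi i\hbar t}\,\Theta^{-1/2}\sum_{k=0}^N\hbar^k\alpha_k .$$
With $q_1=\frac12(\Delta_xS_1-\nabla_xS_1\cdot\nabla_x\log\Theta)$ and $\alpha_{-1}=0$, the transport equations are
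$$(\partial_t+\nabla_xS\cdot\nabla_x+\eps q_1)\alpha_k=\tfrac i2\,\Theta^{1/2}\Delta_x(\Theta^{-1/2}\alpha_{k-1}).$$
We integrate them along the trajectories, with $\alpha_0=1$ and $\alpha_k=0$ for $k\ge1$ at time $0$. By the previous paragraph, each $\alpha_k$ is tame, and it differs from its value at $V=0$ by $\eps$ times a tame function. Moreover $\alpha_k/t$ is tame for $k\ge1$. Hence $(i\hbar\partial_t-P_0-\eps V)K=O(\hbar^NL^C)$.

Lift $\psi_\hbar$ to a neighborhood of $y_0$ in $\tM$, and set
$$\tilde v(t,x)=\chi\Big(\frac{d(x,y_0)}{3AL}\Big)\int K(t,x,y)\psi_\hbar(y)\,dy .$$
By stationary phase, $\tilde v(t)\to\psi_\hbar$ in $L^2$ as $t\to0$. Where the cutoff is not locally constant, we have $|\nabla_yS|\ge5/2$, so the phase $S+\eta_0\cdot y$ is nonstationary. There the integral and its $x$-derivatives are $O((t\hbar)^\infty)$. The support of $\tilde v$ meets $O(\hbar^{-C_A})$ fundamental domains, with $C_A$ independent of $N$. For $N$ large, Duhamel's formula on $M$ gives $\|u_V(t)-\pi_*\tilde v(t)\|\le\hbar^{11}$.

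\subsection{Proof of proposition~\ref{p:wkb}}

Let $t\ge1$. Put $s=\hbar/w$, $S_V(x)=S(t,x,y_0)$ and $\eta(x)=t^{-1}\exp_{y_0}^{-1}(x)$. In the integral defining $\tilde v$, substitute $y=sz$. By \eqref{e:action},
$$\frac{S(t,x,sz)-S_V(x)}\hbar=-\frac{\eta(x)\cdot z}w+\frac{s^2}\hbar\,q(x,sz)(z,z)+\frac\eps w\,l_V(x,sz)\cdot z,$$
where $q$ and $l_V$ are real and tame, and $q$ does not depend on $V$. By \eqref{e:param}, $s^2\le\hbar$ and $\eps\le w$. Also $C_\hbar\asymp1/s$. Consequently,
\begin{equation}\label{e:beta}
\tilde v=\frac{e^{iS_V/\hbar}}{w\sqrt j}\cdot\frac{\sqrt r}t\int e^{-iz\cdot(\eta(x)-\eta_0)/w}\,b_V(x,z)\,dz,
\end{equation}
where $b_V$ and $\frac w\eps(b_V-b_0)$ are tame functions of $(x,V)$ with values in the Schwartz class.

The integral is $O(\hbar^\infty)$ unless $|r-t|,|\theta|\le\frac12\hbar^{-\delta}w$. We define $v_V$ by multiplying $\tilde v$ by
$$\zeta(V)\,\chi\big(2\hbar^\delta(r-t)/w\big)\,\chi\big(2\hbar^\delta\theta/w\big).$$
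On $\Omega$, the vector $(\eta-\eta_0)/w$ is a smooth function of $((r-t)/w,\theta/w)$ whose derivatives of positive order are bounded. This gives the stated form of $\beta_V$.

Finally, let $V=0$ and $x\in\Omega_-$. Up to an error $O(L^C\hbar^\delta)$ and a factor of modulus comparable to $1$, the integral in \eqref{e:beta} is
$$\int\exp\Big(-\frac{|z|^2}2+i\,\frac{s^2}\hbar\,q(x,0)(z,z)\Big)dz .$$
Its modulus is $2\pi|\det(1-2is^2\hbar^{-1}q(x,0))|^{-1/2}\ge L^{-C}$. \qed

\end{document}
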